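\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\renewcommand{\setminus}{\smallsetminus}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\tG}{\widetilde G}
\newcommand{\trho}{\tilde\rho}
\newcommand{\cS}{\mathcal S}
\newcommand{\Defn}[1]{{\boldmath\it\bfseries #1}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\title[Asymptotic gluing of static black holes]{Asymptotic gluing and the topology of static vacuum black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that topological censorship is the only restriction on the topology of static vacuum black holes with negative cosmological constant.
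A compact connected $n$-manifold, with boundary divided into a horizon and a conformal boundary, carries such a solution with prescribed surface gravities exactly when the conformal boundary is connected and carries the fundamental group.
This holds for $n\geq 5$, for orientable manifolds when $n=3$, and up to connected sum with copies of $S^2\times S^2$ when $n=4$.
The proof adapts the asymptotic gluing method of \cite{AILS}, with the hyperbolic neck replaced by a slowly varying family of explicit Einstein metrics.
\end{abstract}

\maketitle

\section{Introduction}

An asymptotically flat static vacuum black hole in $3+1$ dimensions is a Schwarzschild solution, so its horizon is a single sphere; see \cite{BM}.
When the cosmological constant is negative, the metric on the conformal boundary is free data and there are many more static solutions.
Their classification was taken up by Chru\'sciel and Simon \cite{CS}.
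The one general restriction known on their topology is \emph{topological censorship} \cite{FSW,GSWW1,GSWW2}: the conformal boundary is connected, and every loop outside the horizon can be deformed into it.

To our knowledge it has remained open whether this is the only restriction.
The infinite-dimensional families of \cite{ACD1,ACD2,CDK}, like the numerical solutions of \cite{CSWMK}, are deformations of explicit metrics and inherit their topology.
Static configurations of several black holes were found numerically in \cite{DGSW} and have recently been constructed in \cite{Many,LR,Oz}, but these results concern a positive cosmological constant.

In this paper we prove the converse of topological censorship by gluing at the conformal boundary.
Such gluing has been carried out for initial data sets \cite{ILS,AILS} and for Riemannian Einstein metrics \cite{MP}.
Those constructions join neighborhoods of points through a piece of hyperbolic space, and they do not preserve a static Killing field.
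Ours does, and it attaches handles of every index that topological censorship allows.

\subsection{Static vacuum solutions}
Let $\overline M$ be a compact smooth manifold of dimension $n\geq3$ with $\partial\overline M=\Sigma\sqcup H$.
We allow $H$ to be empty, but every component of $\overline M$ must meet $\Sigma$.
Set $M=\overline M\setminus\Sigma$ and let $\rho$ be a smooth defining function for $\Sigma$.
A smooth metric $g$ and a smooth function $V\geq 0$ on $M$ form a \Defn{static vacuum solution} if
\begin{enumerate}
\item $V^{-1}(0)=H$;
\item the static equations hold:
\begin{equation}\label{static}
\Hess_gV=V(\Ric[g]+ng),\qquad \Delta_gV=nV;
\end{equation}
\item near $\Sigma$ the tensors $\rho^2g$ and $\rho V$ extend to a $C^2$ metric and a positive $C^2$ function, and the \Defn{boundary metric} $\gamma=V^{-2}g|_{T\Sigma}$ is smooth.
\end{enumerate}
The spacetime metric $-V^2dt^2+g$ is then Einstein with constant $-n$, and its conformal infinity is $(\R\times\Sigma,[-dt^2+\gamma])$.
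We call $H$ the \Defn{horizon}.
On each component $H_i$ of $H$ the function $|dV|_g$ is a positive constant $\kappa_i$, the \Defn{surface gravity}.

For connected $\overline M$, topological censorship is the condition
\begin{equation}\label{TC}
\Sigma\text{ is connected and }\pi_1(\Sigma)\to\pi_1(\overline M)\text{ is surjective.}
\end{equation}

\subsection{Statement of the main results}

\begin{thm}\label{main}
Suppose that $\overline M$ is connected, and that it is orientable if $n=3$.
Assign a number $\kappa_i>0$ to each component of $H$.
\begin{enumerate}[label=(\alph*)]
\item If $\overline M$ carries a static vacuum solution, then \eqref{TC} holds.
\item If \eqref{TC} holds and $n\neq4$, then $\overline M$ carries a static vacuum solution with surface gravities $\kappa_i$.
\item If \eqref{TC} holds and $n=4$, then the same is true of $\overline M\mathbin{\#}\ell(S^2\times S^2)$ for some $\ell\geq0$.
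One can take $\ell=0$ if $\overline M$ has a handle decomposition relative to $\Sigma$ without handles of index $0$ or $1$.
\end{enumerate}
\end{thm}

Part (a) is the known result quoted above; we include a short proof under our hypotheses.
Parts (b) and (c) are new. They have the following consequences.

\begin{cor}\label{cor:horizons}\hfill
\begin{enumerate}[label=(\alph*)]
\item For $n=3$, there is an orientable static vacuum solution with horizon components of genera $\mathfrak g_1,\dots,\mathfrak g_N$ and with $\Sigma$ connected of genus $\mathfrak g$ if and only if $\sum\mathfrak g_i\leq\mathfrak g$.
\item Every closed $(n-1)$-manifold $H$, connected or not, is the horizon of a connected static vacuum solution.
If $n\geq4$ and $H$ is oriented, then $\Sigma$ can be any connected manifold oriented cobordant to $H$.
\end{enumerate}
\end{cor}

Thus the genus inequality of \cite{GSWW1} is sharp.
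In $4+1$ dimensions, any finite collection of closed orientable $3$-manifolds occurs as the horizon with $\Sigma=S^3$; this includes black rings, black lenses and black Saturns.

Theorem \ref{main} rests on a gluing theorem.
The terms \emph{regular} and \emph{nondegenerate} are defined in \S\ref{sec:spaces}.
The first is a mild smoothness condition, and the second says that the linearized equations have no decaying static solutions.

\begin{thm}\label{glue}
Let $(g,V)$ be a regular nondegenerate static vacuum solution on $\overline M$, which may be disconnected.
Let $K\subset\Sigma$ be an embedded framed $k$-sphere with $0\leq k\leq n-3$.
For each small $\epsilon>0$ we define a manifold $\overline M_\epsilon$ by attaching a $(k+1)$-handle along $K$.
It carries a regular nondegenerate static vacuum solution $(g_\epsilon,V_\epsilon)$ with the same surface gravities as $(g,V)$ and with the following properties.
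\begin{description}
\item[Convergence in the exterior region]
Each compact subset of $M$ lies in $M_\epsilon$ for small $\epsilon$, and there $(g_\epsilon,V_\epsilon)\to(g,V)$ smoothly.
\item[Convergence in the neck]
Along the handle, the metrics $V_\epsilon^2dt^2+g_\epsilon$ subconverge in the pointed $C^2$ sense to the explicit Einstein manifolds $Z_c$ of \S\ref{sec:models}, provided the base points stay in a fixed compact part of the open cocore.
\item[The boundary metric]
The boundary metric $\gamma_\epsilon$ equals $\gamma$ at distance greater than $2\epsilon$ from $K$.
It is determined by $\gamma$, the framed sphere $K$, and $\epsilon$.
\end{description}
\end{thm}

The case $k=0$ is a static counterpart of the two-body data of \cite{AILS}.

\begin{cor}\label{cor:Nbody}
Let $n=3$, and let $m_1,\dots,m_N$ be positive numbers different from $2/(3\sqrt3)$.
There is a single metric on $S^2$ that is, for every $I\subset\{1,\dots,N\}$, the boundary metric of a connected static vacuum solution with exactly $|I|$ horizon components.
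Given compact parts of the Schwarzschild--anti-de Sitter exteriors of masses $m_i$, horizons included, we can arrange that this solution contains disjoint copies of those with $i\in I$, up to an arbitrarily small error.
\end{cor}

We emphasize that the boundary metric is not prescribed in these results.
It has long thin necks, so nothing here bears on uniqueness when $\gamma$ is round.
We also do not know whether the stabilization in Theorem \ref{main}(c) is ever needed.

\subsection{Overview of the construction}
We take three ideas from Allen, Isenberg, Lee and Stavrov Allen \cite{AILS}, whose work builds on \cite{ILS}.
The first is to splice at a small scale near the conformal boundary while keeping a second-order boundary condition exactly.
Here a reflection symmetry plays the role of their shear-free condition.
The second is to measure errors with the weight $\trho=\rho/\omega$, where $\omega$ is the local scale of the neck.
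The third is to obtain uniform inverses by blowup, using vanishing theorems on the limit spaces.

The neck itself has to be different.
Suppose that two solutions were joined through the half-space model of hyperbolic space, with $r^2=|x|^2+y^2$.
The function $V$ would have to resemble a multiple of $1/y$ for $r\gg1$ and a multiple of $r^2/y$ for $r\ll1$.
No static potential of hyperbolic space does both.
In Riemannian terms one must glue along $\R\times K$ rather than at a point, and Mazzeo and Pacard note that their method does not extend directly to submanifolds \cite[\S1]{MP}.

We therefore write hyperbolic space as a bundle of hemispheres over a base of curvature $-1$, and deform it through Einstein metrics $Z_c$ whose base has curvature $-c^2$.
Along the neck we let $c$ decrease slowly from $1$ to $0$.
Once the base is flat, it can be closed off by a very large disc.
The main analytic point is that a single explicit function is a supersolution on all of the $Z_c$.

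Several ingredients of this scheme come from elsewhere.
The slow deformation recalls the surgery of Gromov and Lawson \cite{GrL}, and the interpolation between hyperbolic and flat bases appears in work of Ammann, Dahl and Humbert on the Yamabe invariant \cite{ADH}.
Kottler metrics serve as gluing models in \cite{An,FP}.
The warped product that raises their dimension is of the type studied in \cite{GoL}.
The use of powers of $\rho$ as barriers goes back to \cite{GL}, and the gauge is that of \cite{Bi}.

The paper is organized as follows.
In \S\ref{sec:spaces} we set up function spaces, and in \S\ref{sec:models} we introduce the models.
The spliced manifolds and metrics are built in \S\ref{sec:manifold} and \S\ref{sec:metrics}, and are corrected to exact solutions in \S\ref{sec:einstein}.
The main results are proved in \S\ref{sec:proof}.
The appendix contains the proof of uniform invertibility.

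\section{Function spaces}\label{sec:spaces}

We fix $\alpha\in(0,1)$ and the weight $\delta=3/2$.
We also fix a smooth nondecreasing function $\chi$ that equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$.

\subsection{Static tensor fields}
We work with the Riemannian metric $G=V^2dt^2+g$ on $\R\times(M\setminus H)$.
The equations \eqref{static} are equivalent to the vanishing of
\[
E(G)=\Ric[G]+nG .
\]
Since the surface gravities may differ, no single period for $t$ makes $G$ smooth, and we treat each horizon separately.

A tensor field on $\R\times(M\setminus H)$ is \Defn{static} if it is invariant under all maps $t\mapsto\pm t+t_0$.
Fix the numbers $\kappa_i$ and collars $H_i\times[0,1)$.
A static tensor field descends under $(t,q,s)\mapsto(q,se^{\sqrt{-1}\kappa_it})$ to $H_i\times(D^2\setminus\{0\})$.
We call $H_i\times D^2$ a \Defn{horizon chart}.
Whenever we say that a static field is smooth or $C^{l,\alpha}$, we require it to extend over the horizon charts with that regularity.
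A smooth static metric then has the form $V^2dt^2+g$, where $g$ and $V$ are smooth on $M$, and $V=0$ and $|dV|_g=\kappa_i$ on $H_i$.

Natural differential operators preserve static fields, and static functions are functions on $M$.
Points of $H$ are interior points of the horizon charts.
Hence the maximum principle and interior elliptic estimates apply there, and integration by parts against $V\,d\mathrm{vol}_g$ produces no terms on $H$.
We always take $\rho$ to be positive on $M$ and constant near $H$.

\subsection{Even pairs and H\"older spaces}
Consider a coordinate ball in $\R^{n+1}$ centered on the hyperplane $\{x^0=0\}$.
A $C^{2,\alpha}$ metric $\overline G$ and a smooth function $\rho$ form an \Defn{even pair} if $\overline G$ is invariant under $x^0\mapsto-x^0$, the function $\rho/x^0$ is positive and even, and $|d\rho|_{\overline G}=1$ where $x^0=0$.
We set $G=\rho^{-2}\overline G$ where $x^0>0$.
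A family of even pairs is \Defn{bounded} if $\overline G$ and $\overline G{}^{-1}$ are bounded in $C^{2,\alpha}$ and $\log(\rho/x^0)$ is bounded in $C^4$.

Rescaling the coordinates by the value of $\rho$ about each point gives the \Defn{M\"obius charts} of \cite{Lee}.
In them, the metrics $G$ of a bounded family are uniformly positive and bounded in $C^{2,\alpha}$.
Where $\rho$ is bounded below we use ordinary charts and horizon charts.
The $C^{l,\alpha}_s$ norm of a tensor field is the supremum over all charts of $\rho^{-s}$ times its $C^{l,\alpha}$ norm.
We use $|\cdot|_G$ to compute the $C^0_s$ norm.
Except in Proposition \ref{prop:model-kernel}, these spaces consist of static fields.

\begin{lemma}\label{lemma:even}
The following hold uniformly in a bounded family of even pairs, after shrinking the ball.
\begin{enumerate}[label=(\alph*)]
\item For two pairs with the same $\rho$ we have
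$\|E(G)-E(G')\|_{C^{0,\alpha}_2}\leq C\|\overline G-\overline G{}'\|_{C^{2,\alpha}}$.
If $\overline G$ is smooth, then $E(G)$ extends smoothly to $\{x^0=0\}$.
\item The sectional curvatures of $G$ are $-1+O(\rho)$, and $\Delta_G\rho^s=(s(s-n)+O(\rho))\rho^s$.
\end{enumerate}
\end{lemma}

\begin{proof}
With derivatives on the right taken with respect to $\overline G$,
\begin{equation}\label{conformal}
E(G)=\Ric[\overline G]+\frac{(n-1)\Hess\rho+(\Delta\rho)\overline G}{\rho}-n\,\frac{|d\rho|^2-1}{\rho^2}\,\overline G .
\end{equation}
The function $|d\rho|^2-1$ is even and vanishes on $\{x^0=0\}$, so it vanishes there to second order.
The tensor $\Hess\rho$ changes sign under the reflection, so only its mixed components can be nonzero on $\{x^0=0\}$.
These are tangential derivatives of $\frac12|d\rho|^2$, and so they vanish too.
By Taylor's formula with integral remainder, the right side of \eqref{conformal} lies in $C^{0,\alpha}$ up to $\{x^0=0\}$ and is a Lipschitz function of $\overline G\in C^{2,\alpha}$.
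A covariant $2$-tensor that is $C^{0,\alpha}$ up to the boundary lies in $C^{0,\alpha}_2$, which proves (a).
Part (b) follows from the conformal transformation laws for the curvature and the Laplacian.
\end{proof}

A smooth static metric $G$ is \Defn{regular} if there are a collar $\Sigma\times[0,y_0)$, with coordinate $y$, and a smooth metric $\gamma$ on $\Sigma$ such that on the collar
\begin{equation}\label{regular}
G=y^{-2}(dy^2+dt^2+\gamma)+\eta,\qquad \eta\in C^{2,\alpha}_2 .
\end{equation}
The estimates of Lemma \ref{lemma:even}(b) persist under perturbations bounded in $C^{2,\alpha}_2$, so they hold for regular metrics.

\begin{lemma}\label{lemma:regular}
Let $G$ be a smooth static metric such that $\rho^2G$ extends smoothly to a metric up to $\Sigma$ and $|E(G)|_G=O(\rho^2)$.
Then $G$ is regular.
\end{lemma}

\begin{proof}
By \eqref{conformal} we have $|d\rho|_{\rho^2G}=1$ on $\Sigma$.
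By \cite[Lemma 5.2]{GL} there is a unique defining function $y$ near the boundary for which $y^2G=dy^2+\hat G_y$ with $\hat G_0=dt^2+\gamma$.
Uniqueness makes this decomposition static.
Applying \eqref{conformal} to $y$ shows that $\Hess y=0$ on the boundary, so $\hat G_y=\hat G_0+O(y^2)$.
\end{proof}

\subsection{The linearized operator}
On symmetric $2$-tensors define
\[
P_Gh=\nabla^*\nabla h-2\mathring Rh,\qquad(\mathring Rh)_{ij}=R_{ikjl}h^{kl}.
\]
The sign is such that $\mathring Rh=h-(\tr h)G$ in hyperbolic space.
If $E(G)=0$, then $P_G=\Delta_L+2n$, where $\Delta_L$ is the Lichnerowicz Laplacian.
A regular solution is \Defn{nondegenerate} if $P_G$ is injective on $C^{2,\alpha}_\delta$.

Let $\lambda_G$ be the largest eigenvalue of $\mathring R$ at each point, and set $\cS_G=-\Delta_G-2\lambda_G$.
Expanding $\Delta|h|^2$ gives the Kato inequality: where $h\neq0$,
\begin{equation}\label{kato}
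\cS_G|h|\leq|P_Gh|-\frac{|\nabla h|^2-\big|\nabla|h|\big|^2}{|h|}\leq |P_Gh|.
\end{equation}
Lemma \ref{lemma:even}(b) gives $\cS_G\rho^s=(s(n-s)-2+O(\rho))\rho^s$.
Since $n\geq3$, there is $\rho_0>0$ such that
\begin{equation}\label{barrier}
\cS_G\rho^s\geq\tfrac18\rho^s\quad\text{ where }\rho\leq\rho_0,\quad\text{ for }s\in\{\tfrac54,\tfrac32\}.
\end{equation}

\begin{lemma}\label{lemma:comparison}
Let $\Omega\subset M$ be open and let $h$ be a static $C^2$ tensor field.
Suppose that smooth static functions $u\geq0$ and $u_0>0$ satisfy $\cS_Gu\geq|P_Gh|$ and $\cS_Gu_0>0$ in $\Omega$.
If $|h|\leq u$ on the frontier of $\Omega$ in $M$, and $|h|/u_0\to0$ as $\rho\to0$ in $\Omega$, then $|h|\leq u$ in $\Omega$.
The same holds if one function is added to both $P_G$ and $\cS_G$.
\end{lemma}

\begin{proof}
Otherwise $(|h|-u)/u_0$ attains a positive maximum $\theta$ in $\Omega$, at a point where $h\neq0$.
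There $f=|h|-u-\theta u_0$ has a local maximum equal to zero, so $\cS_Gf\geq0$.
But \eqref{kato} gives $\cS_Gf\leq-\theta\cS_Gu_0<0$.
\end{proof}

Taking $u_0=\rho^{5/4}$ and $u$ a multiple of $\rho^\delta$, we find for $h\in C^{2,\alpha}_\delta$ that
\begin{equation}\label{away}
\|h\|_{C^0_\delta}\leq\sup_{\rho\geq\rho_0}\rho^{-\delta}|h|+8\|P_Gh\|_{C^0_\delta}.
\end{equation}

\begin{prop}\label{prop:fredholm}
If $G$ is regular, then $P_G\colon C^{2,\alpha}_\delta\to C^{0,\alpha}_\delta$ is Fredholm of index zero.
\end{prop}

\begin{proof}
Choose a compactly supported smooth static function $\vartheta\geq0$ so large that $\cS_G+\vartheta$ satisfies \eqref{barrier} on all of $M$.
By Lemma \ref{lemma:comparison}, $P_G+\vartheta$ is injective on $C^{2,\alpha}_\delta$.

Consider the Dirichlet problem for $P_G+\vartheta$ on static fields over $\{\rho>\sigma\}$, with $\sigma$ small.
It is self-adjoint with compact resolvent.
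Its weak solutions are classical, as one sees by averaging test fields over $t$ in each chart.
By Lemma \ref{lemma:comparison} it has no kernel, and its solution with source $f\in C^{0,\alpha}_\delta$ satisfies $|h|\leq8\|f\|_{C^0_\delta}\rho^\delta$.
Letting $\sigma\to0$ and using the Schauder estimates shows that $P_G+\vartheta$ is surjective.
Finally, multiplication by $\vartheta$ is a compact operator.
\end{proof}

\section{The model metrics}\label{sec:models}

Fix integers $p\geq2$ and $j\geq0$ with $p+j+1=n$.
For $c\in[0,1]$ let $(\mathbb B_c,b_c)$ be the simply connected $p$-dimensional space form of curvature $-c^2$.
Consider the hemisphere
\[
F=\{(\zeta,\xi,\rho)\in\R^2\times\R^j\times[0,\infty):|\zeta|^2+|\xi|^2+\rho^2=1\}.
\]
On $F$ set $z=(|\xi|^2+\rho^2)^{1/2}$ and $\phi=\arg\zeta$, and regard $(\xi,\rho)/z$ as a point of the unit sphere $S^j$.
Define
\begin{equation}\label{fibre}
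\begin{gathered}
\Theta=c^2+(1-c^2)z^{p-1},\qquad U=1-z^2\Theta,\qquad \beta=2/|U'(1)|,\\
f_c=\frac{dz^2}{U}+\beta^2U\,d\phi^2+z^2g_{S^j}.
\end{gathered}
\end{equation}
The choice of $\beta$ makes $f_c$ smooth at $\zeta=0$.
The \Defn{model space} $Z_c$ is $\mathbb B_c\times\{\rho>0\}$ with the metric
\[
\rho^{-2}(b_c+f_c).
\]
The metric $f_1$ is round and $Z_1$ is hyperbolic space.
When $j=0$, the space $Z_0$ is the Riemannian form of the soliton of Horowitz and Myers \cite{HM}.

The metric $f_c$ need not be smooth at $z=0$.
For small $\epsilon>0$ we let $f_{c,\epsilon}$ be given by \eqref{fibre} with $z^{p-1}$ replaced by $\chi(z/\epsilon)z^{p-1}$.
Note that $f_{1,\epsilon}=f_1$.

\begin{lemma}\label{lemma:smoothing}
The metrics $f_c$ and $f_{c,\epsilon}$ extend to the full sphere, invariantly under $\rho\mapsto-\rho$, and $|d\rho|=1$ on the equator.
The metrics $f_{c,\epsilon}$ are smooth, $f_c$ depends smoothly on $c$ in $C^{2,\alpha}$, and
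$\|f_{c,\epsilon}-f_c\|_{C^{2,\alpha}}\leq C\epsilon^{1-\alpha}$.
The same bound holds for derivatives with respect to $c$.
\end{lemma}

\begin{proof}
Near $z=0$ we can use $(\xi,\rho,\phi)$ as coordinates, and
\[
f_c=|d\xi|^2+d\rho^2+\frac{\Theta}{U}\,(\xi\cdot d\xi+\rho\,d\rho)^2+\beta^2U\,d\phi^2 .
\]
The only nonsmooth ingredients are products of $z^{p-1}$ with quadratic forms in $(\xi,\rho)$.
These are homogeneous of degree $p+1\geq3$, hence $C^{2,1}$.
The cutoff removes them near $z=0$, and changes their derivatives of order $l\leq3$ by $O(\epsilon^{3-l})$.
Finally, in both cases $|d\rho|^2=1-\rho^2\Theta$.
\end{proof}

\begin{prop}\label{prop:model}
The metric of $Z_c$ is Einstein with constant $-n$.
Setting $\nu=(1-c^2)z^{p-1}\rho^2\in[0,1]$, we have $2\lambda\leq2+(p-1)(p+2)\nu$ and
\begin{equation}\label{laplace}
-\Delta\rho^s=\big(s(n-s)+s(s-p+1)c^2\rho^2+s^2\nu\big)\rho^s .
\end{equation}
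In particular,
\begin{equation}\label{super}
\cS\rho^p\geq pc^2\rho^{p+2}\geq0 .
\end{equation}
\end{prop}

\begin{proof}
Let $\psi=\rho/z$ and $r=1/z$.
The metric $\psi^{-2}g_{S^j}$ is that of the hyperbolic space $\mathbb H^j$, on which $1/\psi$ is the hyperbolic cosine of the distance to the origin.
The metric of $Z_c$ is the warped product $g_{\mathbb H^j}+\psi^{-2}G_Y$, where $G_Y$ is the Kottler metric
\[
G_Y=\frac{dr^2}{A}+\beta^2A\,d\phi^2+r^2b_c,\qquad A=r^2-c^2-(1-c^2)r^{1-p}.
\]
If $j=0$, then $\psi=1$ and $Z_c=Y$.

Take an orthonormal frame with $e_1,e_2$ in the directions of $r$ and $\phi$, with vectors $e_a$ tangent to $\mathbb B_c$, and with the remaining vectors tangent to $\mathbb H^j$.
The associated basis of $2$-forms diagonalizes the curvature operator.
The sectional curvatures of $G_Y$ on the planes $12$, $1a$ or $2a$, and $ab$ are $-A''/2$, $-A'/2r$, and $-(c^2+A)/r^2$.
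The warping multiplies their differences from $-1$ by $\psi^2$.
Thus the sectional curvatures of $Z_c$ are $-1+w_{il}$, where
\[
w_{12}=\tfrac12p(p-1)\nu,\qquad w_{1a}=w_{2a}=-\tfrac12(p-1)\nu,\qquad w_{ab}=\nu,
\]
and $w_{il}=0$ if either direction is tangent to $\mathbb H^j$.
Put $w_{ii}=0$.
The rows of $(w_{il})$ sum to zero, so the metric is Einstein.

The operator $\mathring R$ is the sum of its hyperbolic counterpart, whose largest eigenvalue is $1$, and a second operator.
The latter multiplies the off-diagonal component $h_{il}$ by $-w_{il}$, and acts on the diagonal of $h$ by the matrix $(w_{il})$.
The eigenvalues of this matrix are $0$, $-w_{12}$, $-\nu$, and $\frac12(p-1)(p+2)\nu$.
The last belongs to the vector with entries $p,p$ in the directions $e_1,e_2$ and $-2$ in the directions $e_a$.
This proves the bound on $\lambda$.

Next, $\Delta=\psi^2\Delta_Y+\Delta_{\mathbb H^j}-(p+2)\langle d\log\psi,d\,\cdot\,\rangle$.
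On functions of $r$ we have $\Delta_Y=r^{-p}\partial_r(r^pA\,\partial_r)$, and on $\mathbb H^j$ we have $\Hess\psi^{-1}=\psi^{-1}g_{\mathbb H^j}$.
These give
\begin{align*}
-\Delta_Yz^s&=\big(s(p+1-s)+s(s-p+1)c^2z^2+s^2(1-c^2)z^{p+1}\big)z^s,\\
-\Delta\psi^s&=\big(s(n-s)(1-\psi^2)+sj\psi^2\big)\psi^s .
\end{align*}
Since $\rho=z\psi$ and $p+1+j=n$, we obtain \eqref{laplace}.
Taking $s=p$ yields
\[
\cS\rho^p\geq\big(p(n-p)-2-(p-2)\nu+pc^2\rho^2\big)\rho^p ,
\]
and \eqref{super} follows because $n-p\geq1$ and $\nu\leq1$.
\end{proof}

\section{The spliced manifold $M_\epsilon$}\label{sec:manifold}

We now begin the proof of Theorem \ref{glue}.
Let $G$ be the given solution, written as in \eqref{regular}, and set
\[
p=k+2,\qquad j=n-3-k,\qquad T=\log(1/\epsilon).
\]
We write $X\lesssim X'$ if $X\leq CX'$ with $C$ independent of $\epsilon$.

\subsection{Coordinates near $K$}
After orthonormalizing the framing, the normal exponential map of $\gamma$ identifies a neighborhood of $K$ in $\Sigma$ with the product of $K$ and a ball in $\R^{j+2}$, with coordinate $w$.
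If $\gamma_K$ is the metric induced on $K$, then
\[
\gamma=\gamma_0+O(|w|),\qquad\text{where }\gamma_0=\gamma_K+|dw|^2 .
\]
Set $\omega=(|w|^2+y^2)^{1/2}$, and fix a small $\omega_0$ such that these coordinates are valid for $\omega\leq\omega_0$.
Writing $(w,y)=\omega\,(\zeta,\xi,\rho)$ identifies $\{0<\omega\leq\omega_0\}$ with $K\times(0,\omega_0]\times F$.
In these polar coordinates $\rho=y/\omega$ and
\begin{equation}\label{polar}
\frac{dy^2+dt^2+\gamma_0}{y^2}=\rho^{-2}\left(\frac{d\omega^2+dt^2+\gamma_K}{\omega^2}+f_1\right).
\end{equation}
We extend $y$ to a defining function that is positive on $M$ and constant near $H$.
We extend $\omega$ to a smooth positive function on $\overline M\setminus K$ that is even in $y$ near $\Sigma$ and constant outside a neighborhood of $K$.

\subsection{The handle}
Let $\tau=\log(\epsilon/\omega)$, and define
\[
c(\tau)=1-\chi(3\tau/T),\qquad\varphi(\tau)=T+\int_0^\tau c,\qquad R=e^{\varphi(T)}\geq1/\epsilon .
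\]
For $\tau\leq T/3$ we have $c=1$ and $e^\varphi=1/\omega$, while $c=0$ for $\tau\geq2T/3$.
Fix a metric $\gamma_D$ on the disc $D=D^{k+1}$ that equals $d\sigma^2+\gamma_K$ on a collar of $\partial D=K$, where $\sigma$ is the distance to $\partial D$.
Let $B_\epsilon=(K\times[0,T])\cup D$, with $\tau=T+R\sigma$ on that collar, and put $c=0$ on $D$.
On $\R\times B_\epsilon$ we have the smooth metric
\[
b^\epsilon=\begin{cases}d\tau^2+e^{2\varphi}(dt^2+\gamma_K)&\text{over }K\times[0,T],\\ R^2(dt^2+\gamma_D)&\text{over }D.\end{cases}
\]

The \Defn{spliced manifold} $\overline M_\epsilon$ is the union of the \Defn{exterior} $\overline M\setminus\{\omega<\epsilon\}$ and the \Defn{handle} $B_\epsilon\times F$.
They are joined along $K\times F$, where $\tau=0$, by means of the polar coordinates.
Since $B_\epsilon$ and $F$ are discs of dimensions $k+1$ and $n-k-1$, this is $\overline M$ with a handle attached along the framed sphere $K$.
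The horizon is unchanged.

Following \cite{AILS}, we measure decay by the defining function
\[
\trho=y/\omega\ \text{ on the exterior},\qquad\trho=\rho\ \text{ on the handle}.
\]
It is smooth, $\trho\lesssim1$, and $y\lesssim\trho$ on the exterior.

\section{The spliced metrics}\label{sec:metrics}

We define the \Defn{spliced metric} on the handle by
\begin{equation}\label{handle}
\tG_\epsilon=\rho^{-2}\big(b^\epsilon+f_{c,\epsilon}\big),
\end{equation}
where $c$ is the function on $B_\epsilon$ defined above, and on the exterior by
\begin{equation}\label{exterior}
\tG_\epsilon=G-\big(1-\chi(y/\epsilon)\big)\eta-\big(1-\chi(\omega/\epsilon)\big)y^{-2}(\gamma-\gamma_0).
\end{equation}
Both formulas reduce to \eqref{polar} where $0\leq\tau\leq T/3$.
Thus $\tG_\epsilon$ is a smooth static metric, and it equals $G$ on the part of the exterior where $y\geq2\epsilon$.
Its boundary metric has the properties stated in Theorem \ref{glue}.

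On the collar of the exterior we write $\tG_\epsilon=G^\circ_\epsilon+\chi(y/\epsilon)\eta$, so that
\[
G^\circ_\epsilon=y^{-2}\big(dy^2+dt^2+\gamma_0+\chi(\omega/\epsilon)(\gamma-\gamma_0)\big)
\]
near $K$, and $G_\epsilon^\circ=y^{-2}(dy^2+dt^2+\gamma)$ elsewhere.
On the handle we set $G^\circ_\epsilon=\tG_\epsilon$.
Along the whole conformal boundary $(\trho^2G^\circ_\epsilon,\trho)$ is a smooth even pair, and close to the boundary $G^\circ_\epsilon=\tG_\epsilon$.
By Lemmas \ref{lemma:even} and \ref{lemma:regular}, each $\tG_\epsilon$ is regular.

\subsection{Uniform charts}
We use three types of charts.
Below, $x$ denotes normal coordinates for $dt^2+\gamma_K$ about the projection of the center of the chart.
\begin{itemize}
\item \emph{Type I.} Where $\omega\geq\omega_0/2$ we use a fixed finite collection of charts and their translates in $t$.
\item \emph{Type II.} About a point with $\omega=\omega_1\in[\epsilon/3,\omega_0/2]$ we use $(x,w,y)/\omega_1$. We set $c_1=1$.
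\item \emph{Type III.} About a point with $\tau=\tau_1\in[1,T]$ we use $(\tau-\tau_1,e^{\varphi(\tau_1)}x)$ on the base. Over $D$ we use $R$ times normal coordinates for $dt^2+\gamma_D$. On $F$ we use fixed charts. We let $c_1$ be the value of $c$ at the center.
\end{itemize}
Charts of types II and III identify a region of the spliced manifold with the part of $\mathbb B_{c_1}\times F$ over a ball in the base, and they take $\trho$ to $\rho$.
The ball may always be taken of radius $1/2$.
It may have any fixed radius once $\epsilon$ is small and either $\omega_1$ is small, $\tau_1$ is large, or the center lies over $D$.

\begin{lemma}\label{lemma:charts}
Over a ball of fixed radius,
\[
\big\|\trho^2G^\circ_\epsilon-(b_{c_1}+f_{c_1})\big\|_{C^{2,\alpha}}\lesssim\begin{cases}\omega_1&\text{in a chart of type II},\\1/T&\text{in a chart of type III}.\end{cases}
\]
\end{lemma}

\begin{proof}
In a chart of type II, the rescaled components of $\gamma-\gamma_0$ and of $dt^2+\gamma_K-|dx|^2$ are $O(\omega_1)$ with all derivatives.
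The function $\chi(\omega/\epsilon)$ has bounded derivatives, being locally constant unless $\omega_1$ is comparable to $\epsilon$.
Now use \eqref{polar}.

In a chart of type III, both $c-c_1$ and $\varphi-\varphi(\tau_1)-c_1(\tau-\tau_1)$ are $O(1/T)$ with all derivatives.
The rescaling factors $e^{\varphi(\tau_1)}$ and $R$ are at least $1/\epsilon$.
Hence $b^\epsilon$ is within $O(1/T)$ of $d\tau^2+e^{2c_1(\tau-\tau_1)}|dx|^2$, or over $D$ of the Euclidean metric.
In either case this is $b_{c_1}$.
The fibers are handled by Lemma \ref{lemma:smoothing}.
\end{proof}

Thus the even pairs $(\trho^2G^\circ_\epsilon,\trho)$ form a bounded family.
From now on, norms on $M_\epsilon$ are defined using the associated M\"obius charts and the weight $\trho$.
In each M\"obius chart,
\begin{equation}\label{eta}
\|\eta\|_{C^{2,\alpha}}+\|\chi(y/\epsilon)\eta\|_{C^{2,\alpha}}\lesssim y^2\lesssim\trho^2 .
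\end{equation}
It follows that the Schauder estimates for $P_{\tG_\epsilon}$, and the inequalities \eqref{barrier} and \eqref{away} with $\trho$ in place of $\rho$, hold with constants independent of $\epsilon$.

\begin{prop}\label{prop:error}
$\|E(\tG_\epsilon)\|_{C^{0,\alpha}_\delta}\lesssim1/T$.
\end{prop}

\begin{proof}
We estimate the $C^{0,\alpha}$ norm in each M\"obius chart.
Where $\omega\geq3\epsilon$, the difference $\tG_\epsilon-G$ is supported in $\{y\leq2\epsilon\}$ and is $O(y^2)$ in $C^{2,\alpha}$.
Since $E(G)=0$, the error there is $O(\epsilon^{1/2}y^{3/2})=O(\epsilon^{1/2}\trho^\delta)$.

In the remaining regions we compare with the Einstein metric of $Z_{c_1}$, using Lemmas \ref{lemma:even}(a) and \ref{lemma:charts}.
Where $\epsilon/3\leq\omega\leq3\epsilon$ this gives $E(G^\circ_\epsilon)=O(\epsilon\trho^2)$, and by \eqref{eta} the term $\chi(y/\epsilon)\eta$ contributes $O(\epsilon^2\trho^2)$.
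On the rest of the handle it gives $O(\trho^2/T)$.
\end{proof}

\subsection{Approximate solutions with a given horizon}\label{sec:seeds}
To start an induction on handles we need a second, simpler family.
Let $(H,\gamma_H)$ be any closed connected Riemannian $(n-1)$-manifold, and let $\kappa>0$.
Take $p=n-1$ and $j=0$, so that $F$ is a $2$-disc, and consider on $H\times F$ the metric
\begin{equation}\label{seed}
\tG_\epsilon=\rho^{-2}\big(\epsilon^{-2}\gamma_H+f_{0,\epsilon}\big).
\end{equation}
This time the angle $\phi=\kappa t$ is the time variable.
Then \eqref{seed} is a regular static metric for $\overline M=H\times[0,1]$, written in its horizon chart, and its surface gravity is $\kappa$.
We set $\trho=\rho$.
Normal coordinates for $\gamma_H$, multiplied by $1/\epsilon$, give charts of type III with $c_1=0$ about every point.
Lemma \ref{lemma:charts} and Proposition \ref{prop:error} therefore hold for this family too.

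The following is proved in the appendix.

\begin{prop}\label{prop:invert}
For either family and all small $\epsilon$, the operator $P_{\tG_\epsilon}\colon C^{2,\alpha}_\delta\to C^{0,\alpha}_\delta$ is invertible, and the norm of its inverse is bounded independently of $\epsilon$.
\end{prop}

\section{Analysis of the Einstein equation}\label{sec:einstein}

\begin{prop}\label{prop:solve}
For either family and all small $\epsilon$, there is a smooth static tensor field $h_\epsilon$ with $\|h_\epsilon\|_{C^{2,\alpha}_\delta}\lesssim1/T$ such that $G_\epsilon=\tG_\epsilon+h_\epsilon$ is a regular nondegenerate static vacuum solution.
It has the same boundary metric and surface gravities as $\tG_\epsilon$.
\end{prop}

\begin{proof}
\emph{Existence.}
Write $\tG=\tG_\epsilon$ and $E=E(\tG)$.
For a metric $G'$ let $\mathcal B_{G'}h=-\Div h+\frac12d\tr h$, and let $\mathcal K_{G'}$ be the symmetrized covariant derivative on $1$-forms.
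As in \cite{Bi,MP}, we solve the gauged equation
\begin{equation}\label{gauged}
E(\tG+h)+\mathcal K_{\tG+h}\mathcal B_{\tG}h=0 .
\end{equation}
Its left side is $E+\frac12Lh+Q(h)$, where
\[
Lh=\Delta_Lh+2nh=P_{\tG}h+E\circ h+h\circ E
\]
and $Q$ vanishes to second order.
In each M\"obius chart, the uniform bounds on $\tG$ give, for small $h$ and $h'$,
\begin{equation}\label{quadratic}
\|Q(h)-Q(h')\|_{C^{0,\alpha}}\lesssim\big(\|h\|_{C^{2,\alpha}}+\|h'\|_{C^{2,\alpha}}\big)\|h-h'\|_{C^{2,\alpha}} .
\end{equation}
By Propositions \ref{prop:error} and \ref{prop:invert}, $L$ has a uniformly bounded inverse.
Since $\trho\lesssim1$, the map $h\mapsto-2L^{-1}(E+Q(h))$ is a contraction on the ball of radius $C/T$ in $C^{2,\alpha}_\delta$, for a suitable $C$ and all small $\epsilon$.
Let $h=h_\epsilon$ be its fixed point.
It is smooth, in the horizon charts as well, by elliptic regularity.
In particular the surface gravities are unchanged.

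\emph{The gauge.}
Let $X=\mathcal B_{\tG}h$.
Applying $\mathcal B_{G_\epsilon}$ to \eqref{gauged} and using the contracted Bianchi identity gives $\nabla^*\nabla X-\Ric(X)=0$ with respect to $G_\epsilon$.
For small $\epsilon$ the Ricci tensor of $G_\epsilon$ is negative, and $|X|\to0$ at the conformal boundary.
The maximum principle gives $X=0$, and so $E(G_\epsilon)=0$.

\emph{Boundary regularity.}
Now fix $\epsilon$.
On a collar of the conformal boundary we make $t$ periodic, and we regard the collar as an end of a smoothly conformally compact, asymptotically hyperbolic manifold, for instance its double.
There $L$ has indicial radius $n/2$ by \cite[Proposition D]{Lee}.
This has two consequences.
First, the indicial map of $L$ is invertible for decay rates $s\in(0,n)$.
Second, if $h'\in C^{2,\alpha}_\delta$ and $Lh'\in C^{0,\alpha}_s$ with $\delta<s<n$, then $h'\in C^{2,\alpha}_s$; see \cite[Theorem C and Proposition 6.5]{Lee}.

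By Lemma \ref{lemma:even}, $E$ is smooth up to the boundary.
Smooth covariant $2$-tensors decay at the rate $s=2<n$.
We can therefore choose a static tensor field $h_2$, smooth up to the boundary, such that $E+\frac12Lh_2\in C^{0,\alpha}_3$.
By \eqref{quadratic} we also have $Q(h)\in C^{0,\alpha}_{2\delta}=C^{0,\alpha}_3$.
Hence $L(h-h_2)\in C^{0,\alpha}_3$, and after cutting off to the collar we obtain $h-h_2\in C^{2,\alpha}_{2+\alpha}$.
Thus $h\in C^{2,\alpha}_2$, so $G_\epsilon$ is regular and has the same boundary metric as $\tG$.
Moreover, $\trho^2(h-h_2)\in C^{2,\alpha}_{4+\alpha}$ is of class $C^{2,\alpha}$ up to the boundary by \cite[Lemma 3.7]{Lee}.
The same is then true of $\trho^2G_\epsilon$.

\emph{Nondegeneracy.}
The operator $P_{G_\epsilon}-P_{\tG}$ has norm $O(1/T)$, so $P_{G_\epsilon}$ is invertible by Proposition \ref{prop:invert}.
For fixed $\epsilon$ the function $\trho$ is an ordinary defining function, so this is nondegeneracy.
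\end{proof}

By \cite[Theorem A]{CDLS}, in suitable collar coordinates these solutions have smooth compactifications when $n$ is odd, and polyhomogeneous ones when $n$ is even.

\section{Proofs of the main results}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{glue}]
Apply Proposition \ref{prop:solve} to the metrics \eqref{handle}--\eqref{exterior}.
On a compact subset of $M$ we have $\tG_\epsilon=G$ for small $\epsilon$, while $h_\epsilon\to0$ in $C^{2,\alpha}$.
Elliptic estimates for \eqref{gauged} then give smooth convergence.
Convergence in the neck follows from Lemma \ref{lemma:charts} and the bound on $h_\epsilon$.
The boundary metric is that of $\tG_\epsilon$.
\end{proof}

Anti-de Sitter space is a regular solution on the ball, with $V$ the hyperbolic cosine of the distance to the origin.
It satisfies $\cS_GV^{-s}\geq(s(n-s)-2)V^{-s}$, so Lemma \ref{lemma:comparison} with $u=0$ and $u_0=V^{-5/4}$ shows that it is nondegenerate.
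Proposition \ref{prop:solve}, applied to \eqref{seed}, gives a regular nondegenerate solution on each $H_i\times[0,1]$ with surface gravity $\kappa_i$.
Starting from a disjoint union of these pieces and applying Theorem \ref{glue} repeatedly, we obtain the following.

\begin{prop}\label{prop:handles}
Suppose that $\overline M$ is obtained from $H\times[0,1]$ by adding handles of index at most $n-2$, away from $H\times\{0\}$.
Then $\overline M$ carries a regular nondegenerate static vacuum solution with any prescribed surface gravities.
\end{prop}

Turning the decomposition upside down, the hypothesis says that $\overline M$ has a handle decomposition relative to $\Sigma$ without handles of index $0$ or $1$.

\begin{proof}[Proof of Theorem \ref{main}]
(a) For small $\rho_1$, the hypersurface $\Sigma_1=\{\rho=\rho_1\}$ has negative mean curvature with respect to the unit normal $\mathbf n$ pointing away from $\Sigma$.
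The metric $V^{-2}g$ is complete on $\{\rho\geq\rho_1\}\setminus H$.
If \eqref{TC} fails, then the preimage of $\Sigma_1$ in the universal cover is disconnected.
Since $\Sigma_1$ is compact, there is a shortest geodesic of $V^{-2}g$ among those joining two distinct components.

The hypersurfaces parallel to either end are smooth along this geodesic up to its midpoint.
With respect to $g$ they move with normal speed $V$.
Let $s$ be the parameter of this motion, $\mathit{II}$ the second fundamental form, and $\mathcal H=\Div\mathbf n$ the mean curvature.
By \eqref{static}, the tangential Laplacian of $V$ equals $-V\Ric(\mathbf n,\mathbf n)-\mathcal H\,\partial_{\mathbf n}V$.
The variation formula for mean curvature then gives
\[
\partial_s(\mathcal H/V)=-|\mathit{II}|^2 .
\]
So both hypersurfaces through the midpoint have $\mathcal H<0$.
By minimality they touch there from opposite sides, which forces the sum of their mean curvatures to be nonnegative.
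This is a contradiction.

(b) We verify the hypothesis of Proposition \ref{prop:handles}.
Condition \eqref{TC} says that the pair $(\overline M,\Sigma)$ is $1$-connected.
An $r$-connected cobordism of dimension $n\geq r+4$ has a handle decomposition without handles of index at most $r$ \cite[Theorem 3]{Wall}.
This settles the case $n\geq5$.

For $n=3$, cut $\overline M$ along a maximal family of compressing discs for $\Sigma$.
Each piece inherits \eqref{TC} with respect to its part $\Sigma'$ of the compressed surface.
By the loop theorem, $\Sigma'$ then has the same fundamental group as the piece.
By \cite[Theorem 10.2]{He} and the Poincar\'e conjecture \cite{MT}, the piece is either $\Sigma'\times[0,1]$ or a ball, with finitely many open balls removed.
So it is a ball, or a boundary connected sum of collars of components of $H$.
Regluing along the discs adds $1$-handles.

(c) The second assertion is Proposition \ref{prop:handles}.
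For the first we use the standard device of trading handles by surgery.
Take a decomposition relative to $\Sigma$ with no $0$-handles and with $\ell$ handles of index $1$.
By \eqref{TC}, we can slide the feet of each $1$-handle along $\Sigma$ until it forms a summand $S^1\times B^3$ whose core circle is null-homotopic in $\overline M$.
These circles are isotopic to a trivial link in a $4$-ball.
Surgery on them with suitable framings therefore produces $\overline M\mathbin{\#}\ell(S^2\times S^2)$.
It also replaces each $S^1\times B^3$ by $S^2\times B^2$, that is, each $1$-handle by a $2$-handle.
Now apply Proposition \ref{prop:handles}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:horizons}]
Joining the components of $H\times[0,1]$ by $1$-handles gives the first claim of (b), by Proposition \ref{prop:handles}.
When $n=3$, further $1$-handles raise the genus of $\Sigma$ to any value at least $\sum\mathfrak g_i$.
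Conversely, we have just seen that every orientable solution with $n=3$ lives on a manifold built from $H\times[0,1]$ and balls by adding $1$-handles, and this forces $\sum\mathfrak g_i\leq\mathfrak g$.
Finally, for $n\geq4$ a connected oriented cobordism from $H$ to $\Sigma$ can be made simply connected by surgery on circles, and then Theorem \ref{main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Nbody}]
The Schwarzschild--anti-de Sitter solution with $V^2=r^2+1-2m/r$ is regular by Lemma \ref{lemma:regular}.
For $m\neq2/(3\sqrt3)$, the operator $P_G$ of the smooth Riemannian metric on $\R^2\times S^2$ has no $L^2$ kernel \cite[Theorem A]{CDK}.
By \cite[Theorem C]{Lee} its kernel in $C^{2,\alpha}_\delta$ is the same, so the solution is nondegenerate.

For each $I$, form the disjoint union of $N$ solutions, the $i$th being this one with $m=m_i$ if $i\in I$, and anti-de Sitter space otherwise.
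All $2^N$ unions have the same boundary metric, namely $N$ unit spheres.
Join consecutive spheres by applying Theorem \ref{glue} with $k=0$ a total of $N-1$ times.
At each step use the same framed points and the same small $\epsilon$ for all $I$.
The resulting boundary metric on $S^2$ does not depend on $I$, and the last claim follows from convergence in the exterior region.
\end{proof}

\appendix

\section{Uniform invertibility}

Here we prove Proposition \ref{prop:invert} by the blowup method of \cite[Appendix A]{AILS}.
We first treat the two kinds of limit space.

\subsection{Kernels of the limit operators}

\begin{prop}\label{prop:model-kernel}
Let $c\in[0,1]$.
If a symmetric $2$-tensor field $h$ on $Z_c$, not necessarily static, satisfies $Ph=0$ and $|h|\leq\rho^\delta$, then $h=0$.
\end{prop}

\begin{proof}
Let $\mathcal F$ be the set of all such $h$.
It is compact in $C^2_{\mathrm{loc}}$ by elliptic estimates, and it is invariant under the isometries of $\mathbb B_c$.
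These act transitively on the base, so for any $\rho_1>0$, every continuous function of $\rho$ and $|h|$ attains its supremum over $\mathcal F\times\{\rho\geq\rho_1\}$.

By Proposition \ref{prop:model} we can choose $\rho_0$ so that $\cS\rho^{5/4}>0$ where $\rho\leq\rho_0$.
Let $a$ be the maximum of $\rho^{-p}|h|$ over $\mathcal F\times\{\rho\geq\rho_0\}$.
We claim that $|h|\leq a\rho^p$ everywhere, for all $h\in\mathcal F$.
The quotient $(|h|-a\rho^p)/\rho^{5/4}$ is at most $\rho^{1/4}$.
If its supremum over $\mathcal F\times Z_c$ were positive, it would therefore be attained, necessarily at a point with $\rho<\rho_0$.
In view of \eqref{super}, the argument of Lemma \ref{lemma:comparison} rules this out.

Suppose that $a>0$, and choose $h\in\mathcal F$ with $|h|=a\rho^p$ at some point.
Near any such point, $|h|-a\rho^p$ is smooth and nonpositive, and $\cS(|h|-a\rho^p)\leq0$ by \eqref{kato} and \eqref{super}.
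The strong maximum principle gives $|h|=a\rho^p$ on all of $Z_c$.
Then $\cS|h|\geq0$, and \eqref{kato} shows that $h/|h|$ is parallel.

Two eigenvectors of a parallel symmetric tensor with different eigenvalues span a plane of zero curvature.
The sectional curvatures of $Z_c$ are negative for small $\rho$, so $h$ is a nonzero constant times $\rho^p$ times the metric.
The equation $Ph=0$ now reads $-\Delta\rho^p+2n\rho^p=0$, which contradicts \eqref{laplace}.
Hence $a=0$.
\end{proof}

On the original manifold, the weight $\trho$ does not decay along $K$.
The next result removes this singularity.

\begin{prop}\label{prop:M-kernel}
Let $G$ be the solution in Theorem \ref{glue}.
If a static tensor field $h$ satisfies $P_Gh=0$ and $|h|\leq(y/\omega)^\delta$, then $h=0$.
\end{prop}

\begin{proof}
Write $\rho=y/\omega$, and for small $a,\theta>0$ set
\[
v=\omega^{-a}(\rho^p+\theta\rho^\delta).
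\]
We first compute on $Z_1$, with base metric $\omega^{-2}(d\omega^2+|dx|^2)$.
By \eqref{laplace} and \eqref{super},
\[
\cS(\rho^p+\theta\rho^\delta)\geq p\rho^{p+2}+\theta\big(\tfrac14-C\rho^2\big)\rho^\delta\geq\tfrac18\theta\rho^\delta
\]
if $\theta$ is small enough.
For any function $u$ of $\rho$ we have
\[
\cS(\omega^{-a}u)=\omega^{-a}\big(\cS u-a(a+p-1)\rho^2u\big).
\]
Since $p>\delta$, we can thus fix $a$ so that $\cS v\geq\frac1{16}\theta\omega^{-a}\rho^\delta$ on $Z_1$.

In charts of type II, the metric $G$ differs from that of $Z_1$ by $O(\omega)$ in the intrinsic $C^2$ norm.
Also, $v$ and its first two covariant derivatives are $O(\omega^{-a}\rho^\delta)$.
Hence there is $\omega_*>0$ such that $\cS_Gv>0$ where $\omega\leq\omega_*$.
Where $\omega\geq\omega_*$ we have $|\cS_Gv|\leq Cy^\delta$.

Choose $y_1$ so that \eqref{barrier} holds for the defining function $y$ on $\Omega=\{y<y_1\}$.
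For large $C'$, the function $u_0=v+C'y^{5/4}$ satisfies $\cS_Gu_0>0$ on $\Omega$.
Moreover
\[
\frac{|h|}{u_0}\leq\min\Big\{\frac{\omega^a}{\theta},\ \frac{y^{1/4}}{C'\omega^\delta}\Big\},
\]
which tends to zero uniformly as $y\to0$.
Lemma \ref{lemma:comparison}, with $u$ a large multiple of $y^\delta$, gives $|h|\leq Cy^\delta$.
By the Schauder estimates $h\in C^{2,\alpha}_\delta$ with respect to the weight $y$, and nondegeneracy gives $h=0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:invert}}
By Proposition \ref{prop:fredholm} and the uniform Schauder estimates, it suffices to prove for small $\epsilon$ that
\[
\|h\|_{C^0_\delta}\lesssim\|P_{\tG_\epsilon}h\|_{C^{0,\alpha}_\delta}\qquad\text{for all }h\in C^{2,\alpha}_\delta .
\]
If this fails, there are $\epsilon_i\to0$ and $h_i$ with
\[
\|h_i\|_{C^0_\delta}=1,\qquad\|P_{\tG_{\epsilon_i}}h_i\|_{C^{0,\alpha}_\delta}\to0 .
\]
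The $h_i$ are bounded in $C^{2,\alpha}_\delta$.
By \eqref{away}, for large $i$ there are points $q_i$ with
\begin{equation}\label{points}
\trho(q_i)\geq\rho_0,\qquad|h_i(q_i)|\geq\tfrac12\rho_0^\delta .
\end{equation}
After passing to a subsequence, one of the following cases occurs.
For the family \eqref{seed} only the second arises.

\subsubsection*{Case 1: the $q_i$ lie in the exterior and $\omega(q_i)$ is bounded below}
Then $y(q_i)$ is bounded below by \eqref{points}, so the $q_i$ remain in a compact subset of $M$.
On each compact subset of $M$ we eventually have $\tG_{\epsilon_i}=G$ and $\trho=y/\omega$.
A subsequence of the $h_i$ converges in $C^2_{\mathrm{loc}}$ to a static field $h$ with $P_Gh=0$ and $|h|\leq(y/\omega)^\delta$.
It is nonzero by \eqref{points}, contrary to Proposition \ref{prop:M-kernel}.

\subsubsection*{Case 2: $\omega(q_i)\to0$, or the $q_i$ lie in the handle}
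We center charts at the $q_i$.
We use type II if the $q_i$ lie in the exterior or $\tau(q_i)$ stays bounded, and type III otherwise.
We may assume that the associated values $c_1$ converge to some $c\in[0,1]$.
These charts cover arbitrarily large balls in the base, and in them $\trho=\rho$.
By Lemma \ref{lemma:charts} and the first inequality in \eqref{eta}, the metrics $\tG_{\epsilon_i}$ converge in $C^{2,\alpha}_{\mathrm{loc}}$ to that of $Z_c$.
By \eqref{points} the $q_i$ remain in a compact subset of $Z_c$.
A subsequence of the $h_i$ therefore converges in $C^2_{\mathrm{loc}}$ to a nonzero field $h$ on $Z_c$ with $Ph=0$ and $|h|\leq\rho^\delta$.
This contradicts Proposition \ref{prop:model-kernel}.

Both cases are impossible, and Proposition \ref{prop:invert} follows.\hfill\qed

\begin{thebibliography}{99}

\bibitem{AILS} P.~T. Allen, J.~Isenberg, J.~M. Lee, and I.~Stavrov Allen, \emph{Asymptotic gluing of shear-free hyperboloidal initial data sets}, arXiv:1912.02839.

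\bibitem{ADH} B.~Ammann, M.~Dahl, and E.~Humbert, \emph{Smooth Yamabe invariant and surgery}, J. Differential Geom. 94 (2013).

\bibitem{An} M.~T. Anderson, \emph{Dehn filling and Einstein metrics in higher dimensions}, J. Differential Geom. 73 (2006).

\bibitem{ACD1} M.~T. Anderson, P.~T. Chru\'sciel, and E.~Delay, \emph{Non-trivial, static, geodesically complete, vacuum space-times with a negative cosmological constant}, J. High Energy Phys. 10 (2002), 063.

\bibitem{ACD2} M.~T. Anderson, P.~T. Chru\'sciel, and E.~Delay, \emph{Non-trivial, static, geodesically complete space-times with a negative cosmological constant. II. $n\geq5$}, IRMA Lect. Math. Theor. Phys. 8 (2005).

\bibitem{Bi} O.~Biquard, \emph{M\'etriques d'Einstein asymptotiquement sym\'etriques}, Ast\'erisque 265 (2000).

\bibitem{BM} G.~L. Bunting and A.~K.~M. Masood-ul-Alam, \emph{Nonexistence of multiple black holes in asymptotically Euclidean static vacuum space-time}, Gen. Relativity Gravitation 19 (1987).

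\bibitem{CDK} P.~T. Chru\'sciel, E.~Delay, and P.~Klinger, \emph{On non-degeneracy of Riemannian Schwarzschild-anti de Sitter metrics}, arXiv:1710.07597.

\bibitem{CDLS} P.~T. Chru\'sciel, E.~Delay, J.~M. Lee, and D.~N. Skinner, \emph{Boundary regularity of conformally compact Einstein metrics}, J. Differential Geom. 69 (2005).

\bibitem{CS} P.~T. Chru\'sciel and W.~Simon, \emph{Towards the classification of static vacuum spacetimes with negative cosmological constant}, J. Math. Phys. 42 (2001).

\bibitem{CSWMK} P.~T. Chru\'sciel, J.~Song, R.~Wutte, M.~Maliborski, and K.~Kr\"oncke, \emph{Static vacuum metrics in $(4+1)$ dimensions with $\Lambda<0$ and squashed conformal infinity}, arXiv:2607.22237.

\bibitem{DGSW} \'O.~J.~C. Dias, G.~W. Gibbons, J.~E. Santos, and B.~Way, \emph{Static black binaries in de Sitter space}, Phys. Rev. Lett. 131 (2023), 131401.

\bibitem{FP} J.~Fine and B.~Premoselli, \emph{Examples of compact Einstein four-manifolds with negative curvature}, J. Amer. Math. Soc. 33 (2020).

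\bibitem{FSW} J.~L. Friedman, K.~Schleich, and D.~M. Witt, \emph{Topological censorship}, Phys. Rev. Lett. 71 (1993).

\bibitem{GSWW1} G.~J. Galloway, K.~Schleich, D.~M. Witt, and E.~Woolgar, \emph{Topological censorship and higher genus black holes}, Phys. Rev. D 60 (1999), 104039.

\bibitem{GSWW2} G.~J. Galloway, K.~Schleich, D.~M. Witt, and E.~Woolgar, \emph{The AdS/CFT correspondence conjecture and topological censorship}, arXiv:hep-th/9912119.

\bibitem{GoL} A.~R. Gover and F.~Leitner, \emph{A sub-product construction of Poincar\'e--Einstein metrics}, Internat. J. Math. 20 (2009).

\bibitem{GL} C.~R. Graham and J.~M. Lee, \emph{Einstein metrics with prescribed conformal infinity on the ball}, Adv. Math. 87 (1991).

\bibitem{GrL} M.~Gromov and H.~B. Lawson, \emph{The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. 111 (1980).

\bibitem{He} J.~Hempel, \emph{3-Manifolds}, Ann. of Math. Studies 86, Princeton, 1976.

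\bibitem{HM} G.~T. Horowitz and R.~C. Myers, \emph{The AdS/CFT correspondence and a new positive energy conjecture for general relativity}, Phys. Rev. D 59 (1999), 026005.

\bibitem{ILS} J.~Isenberg, J.~M. Lee, and I.~Stavrov Allen, \emph{Asymptotic gluing of asymptotically hyperbolic solutions to the Einstein constraint equations}, Ann. Henri Poincar\'e 11 (2010).

\bibitem{Lee} J.~M. Lee, \emph{Fredholm operators and Einstein metrics on conformally compact manifolds}, Mem. Amer. Math. Soc. 183 (2006), no.~864.

\bibitem{LR} P.~G. LeFloch and L.~Rozoy, \emph{Schwarzschild-de Sitter space is not rigid}, arXiv:2611.31019.

\bibitem{MP} R.~Mazzeo and F.~Pacard, \emph{Maskit combinations of Poincar\'e--Einstein metrics}, Adv. Math. 204 (2006).

\bibitem{MT} J.~Morgan and G.~Tian, \emph{Ricci flow and the Poincar\'e conjecture}, Clay Math. Monographs 3, 2007.

\bibitem{Oz} T.~Ozuch, \emph{Positive Einstein metrics on infinitely many four-manifolds}, arXiv:2610.08052.

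\bibitem{Many} \emph{Static systems with many black holes and positive cosmological constant}, preprint, arXiv:2612.13691.

\bibitem{Wall} C.~T.~C. Wall, \emph{Geometrical connectivity. I}, J. London Math. Soc. (2) 3 (1971).

\end{thebibliography}

\end{document}
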